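\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
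\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\spe}{sp}

\title{On the class groups of algebraic points on certain curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G30 (primary), 11R29, 14G40 (secondary)}
\keywords{Algebraic point, class group, arithmetic surface, Golod--Shafarevich group}

\begin{document}

\begin{abstract}
Unramified coverings of a curve are known to produce ideal classes in the fields of definition of most of the points in a given pencil. We give explicit curves on which this happens for all but finitely many algebraic points, with no restriction on the degree. In particular, there is a curve over $\Q$ with only finitely many algebraic points whose field of definition has odd class number. The main step is to show that only finitely many horizontal curves can split completely in an infinite \'etale covering of an arithmetic surface. The tools are the arithmetic Hodge index theorem and the Golod--Shafarevich inequality.
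\end{abstract}
\maketitle

\section{Introduction}

Gillibert--Levin \cite{GL} and Bilu--Gillibert \cite{BG} showed how unramified coverings of a curve force ideal classes on the fields of definition of most of its algebraic points. There `most' comes from Hilbert's irreducibility theorem: one considers the fibres of a single map to the line, and discards a thin set of them. We have two goals here. One is to show that on suitable curves `most' can be improved to `all but finitely many', with the points of every degree counted at once.

Write $k(x)$ for the residue field of a closed point $x$, $\rd K$ for the root discriminant of a number field $K$, and $\rk_l\Cl(K)$ for the $l$-rank of its class group. A \emph{height} on a curve will mean a non-negative absolute logarithmic Weil height attached to an ample divisor.

\begin{theorem}\label{main1}
Suppose that $l$ is a prime, $k=\Q(\zeta_l)$, and $n$ is a sufficiently large power of $l$. Let $X_n$ be the smooth projective curve over $k$ given by
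$$y_i^{\,l}=\frac{t-i+l^2n}{t-i}\qquad(1\le i\le n),$$
and let $h$ be a height on it. Then:
\begin{enumerate}
\item All but finitely many closed points $x$ of $X_n$ satisfy $\rk_l\Cl(k(x))>n/2$.
\item There is a constant $C$ such that $k(x)$ has an infinite $l$-class field tower whenever $h(x)+\log\rd k(x)>C$.
\end{enumerate}
\end{theorem}

For $l=2$ this gives a curve over $\Q$ on which only finitely many algebraic points have a field of definition of odd class number. I know of no earlier example of such a curve. Arguments which combine Faltings' theorems with growth of gonality, as in \cite{EHK}, can give finiteness in each degree separately, but do not treat all degrees together.

The other goal is to answer, for arithmetic surfaces, the question which Ihara \cite{Ih83} studied for number fields: how many primes can split completely in an infinite unramified Galois extension? Let $X$ be a smooth projective geometrically connected curve of genus at least $2$ over a number field $k$, and $\cX$ a regular projective flat model of $X$ over $\cO_k$. Let $P$ be a continuous quotient of $\pi_1(\cX)$. A closed point $x$ of $X$ extends to a map $\Spec\cO_{k(x)}\to\cX$. We write $P_x$ for the image of $\pi_1(\Spec\cO_{k(x)})$ in $P$, which is well defined up to conjugacy, and say that $x$ \emph{splits completely} if $P_x=1$.

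\begin{theorem}\label{main2}
Suppose that $\cX$ is as above, $x_0\in X(k)$, and $h$ is a height on $X$. There is a constant $C=C(\cX,x_0,h)$ such that the following hold for every infinite quotient $P$ of $\pi_1(\cX)$ in which $x_0$ splits completely:
\begin{enumerate}
\item Summing over all closed points $x$ of $X$ with $P_x$ finite, we have
$$\sum_x\frac{\log(2+h(x))}{\#P_x}\le C.$$
\item If $h(x)+\log\rd k(x)>C$, then $P_x$ has finite index in $P$.
\end{enumerate}
\end{theorem}

The closest earlier results are the Lefschetz theorems of Ihara \cite{Ih94}, Bost \cite{Bost} and Bost--Charles \cite{BC}. They control the image of the fundamental group of a given horizontal divisor under a hypothesis on that divisor, typically one of positivity. Bost and Charles asked whether $\pi_1(\cX)$ can be infinite for a surface over $\Z$ with a section, and Chenal \cite{Ch} has recently shown that it can.

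We record two corollaries, whose deduction is left to Appendix \ref{app}. The first should be contrasted with the case of number fields, where infinitely many primes can split completely \cite{HMR}.

\begin{corollary}\label{cor1}
Suppose that $\cX$ is as above and that $P$ is any infinite quotient of $\pi_1(\cX)$. For each $B$, only finitely many closed points $x$ of $X$ have $\#P_x\le B$.
\end{corollary}

\begin{corollary}\label{cor2}
Let $k=\Q(\zeta_l)$, and suppose that either
\begin{enumerate}
\item $l$ is $2$ or a regular prime, and $L$ is the maximal pro-$l$ extension of $k$ unramified outside $l$ and $\infty$; or
\item $L$ is a $\Z_l$-extension, with Iwasawa invariant $\mu=0$, of a number field containing $k$.
\end{enumerate}
Then $X_n(L)$ is finite and non-empty for every sufficiently large power $n$ of $l$.
\end{corollary}

Thus the field in (1), the one studied by Anderson and Ihara \cite{AI}, is not large in the sense of Pop. For cyclotomic $\Z_l$-extensions, (2) gives cases of the conjecture of Parshin and Zarhin that Mordell's conjecture persists over such fields (see \cite{SV}); I do not prove that conjecture for general curves. Some restriction on the curve is unavoidable in (1), and so in Theorem \ref{main1}: the Fermat curve of degree $l^a$ has the infinitely many $L$-points $(\zeta^{1/l^a},(1-\zeta)^{1/l^a})$, for $\zeta\in\mu_{l^\infty}$. I should also say that the proof gives no effective bound for the degrees of the exceptional points in Theorem \ref{main1}(1).

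\medskip
Here is an outline of the argument, with an indication of which parts are borrowed. It has two ingredients. The first is a tower of \'etale coverings of a model of $X_n$ which is \emph{flexible}, in that it stays infinite when we force many further points to split. As in \cite{Ch}, the tower comes from the Golod--Shafarevich inequality; the Galois-invariant quotient of the geometric fundamental group from which it starts is the one studied in \cite{FKV}. The device of cutting a tower by deep relations is that of Hajir, Maire and Ramakrishna \cite{HMR}. If Theorem \ref{main1}(1) failed, a compactness argument would let us split as many points as we liked.

The second ingredient is Theorem \ref{main2}, which says that we cannot. Following Nori \cite{Nori} and Bost \cite{Bost}, we apply the Hodge index theorem on a covering of very large degree, with Green functions supported in small discs. The new point is the choice of divisor. We take one central divisor, and attach to it every lift of a split point which meets it, weighted by the intersection number. The self-intersection then involves the sum of the \emph{squares} of the local heights of each point, and this makes each split point contribute a definite amount, whatever its degree or height. The underlying idea of following how the places of a point are shared among the components of a divisor goes back to Runge, Weil and Sprind\v{z}uk; see \cite{Bom}.

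\medskip
Section \ref{sec-tower} constructs the tower. Section \ref{sec-review} recalls what we need from Arakelov theory and derives estimates which are uniform in the covering. Section \ref{sec-proof} combines these to prove both theorems.

\section{Constructing a flexible tower over $X_n$}\label{sec-tower}

In this section $k=\Q(\zeta_l)$, $\lambda=1-\zeta_l$, and implied constants depend only on $l$. Groups are generated in the topological sense. Put
$$f_i=\frac{t-i+l^2n}{t-i},\quad F=k(t),\quad F_1=F\bigl((f_1\cdots f_n)^{1/l}\bigr),\quad F_2=F\bigl(f_1^{1/l},\dots,f_n^{1/l}\bigr).$$
The zeros and poles of the $f_i$ form a set $A$ of $2n$ distinct integers, whose differences are less than $(l^2+1)n$. Hence $\Gal(F_2/F)\cong(\Z/l)^n$, and $F_2$ is the function field of the geometrically connected curve $X_n$, which has genus at least $2$ once $n\ge4$. Since $f_i(\infty)=1$, the point $t=\infty$ splits completely in $F_2$. Fix a point $x_0\in X_n(k)$ above it, and a regular projective model $\cX_n$ over $\cO_k$.

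\begin{proposition}\label{prop-tower}
There is a pro-$l$ group $\tP$, with an open normal subgroup $P$, having the following properties:
\begin{enumerate}
\item $\tP$ is the quotient of a free pro-$l$ group of finite rank by $O(n^2/\log n)$ relations, and $\tP/P\cong(\Z/l)^n$.
\item $P$ is a quotient of $\pi_1(\cX_n)$ in which $x_0$ splits completely.
\item For each closed point $x$ of $X_n$, the group $P_x$ is a quotient of the Galois group of the $l$-class field tower of $k(x)$. In particular it is generated by $\rk_l\Cl(k(x))$ elements.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=\PP^1_k-A$, and let $\Delta$ be the maximal pro-$l$ quotient of $\pi_1(U_{\bar k},\infty)$, which is free of rank $2n-1$. The point $\infty$ gives an action of $G_k$ on $\Delta$. Let $S$ be the set of primes of $k$ dividing $l$ or a difference of two distinct elements of $A$. There are $O(n/\log n)$ prime powers below $(l^2+1)n$, so $\#S=O(n/\log n)$. We impose three sets of relations on $\Delta$.

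\smallskip\emph{Splitting the point $\infty$.} Let $G$ be the quotient of $\Delta$ by the relations $\sigma(\gamma)=\gamma$, for $\sigma\in G_k$ and $\gamma\in\Delta$. Then $G=\Gal(M/F)$, where $M$ is the maximal pro-$l$ extension of $F$ which is unramified over $U$ and in which $\infty$ splits completely. Thus $F_2\subset M$; put $G_2=\Gal(M/F_2)$.

The group $H^1(U_{\bar k},\mu_l)$ is spanned by functions defined over $k$, and $\mu_l\subset k$. So $G_k$ acts trivially on the Frattini quotient of $\Delta$, and acts on $\Delta$ through a pro-$l$ group. This action is unramified at finite primes outside $S$, by the specialization theorem \cite[XIII, \S2]{SGA1}. By Kummer theory its image is generated by $\#S+O(1)$ elements. It is enough to impose $\sigma(\gamma)=\gamma$ for generators $\sigma$ and $\gamma$, since the automorphisms of $\Delta$ which leave a given quotient map unchanged form a closed subgroup. This takes $O(n^2/\log n)$ relations.

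\smallskip\emph{Removing ramification away from $l$.} Starting from $\PP^1$ over $\cO_k[1/l]$, repeatedly blow up the closed points at which two of the sections given by $A$ meet, until these sections are disjoint. Call the result $\cW$. Above a prime $\fq\mid q$, there is one blow-up for each $j\geq1$ and each class modulo $q^j$ containing at least two elements of $A$. There are at most $n$ such classes for each $q^j$, and none unless $q^j<(l^2+1)n$. The exceptional curves and the $2n$ sections therefore form a strict normal crossings divisor $D$ with $O(n^2/\log n)$ components and crossing points.

I claim that $M/F$ is unramified over $\cW-D$. By purity we need only consider the generic point of a fibre of $\PP^1$, say above $\fq\mid q$. Near the point $\infty$ of that fibre, the fibre is the only possible branch locus. By Abhyankar's lemma \cite[XIII, 5.2]{SGA1}, a finite Galois subextension of $M$ is given there, \'etale locally, by adjoining some $q^{1/e}$. As the section $\infty$ splits, $e=1$.

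By the same lemma, the inertia group $I_z\subset G$ of a point $z\in\cW$ is a quotient of $\Z_l^2$; and if $z$ lies on just one component of $D$, it is conjugate to the inertia group of that component. So there are $O(n^2/\log n)$ groups $I_z$ up to conjugacy, and two relations for each suffice to kill every $I_z\cap G_2$. We impose these. A valuation of $M$ whose ring contains $\cO_k[1/l]$ has a centre $z$ on $\cW$, and its inertia group lies in a conjugate of $I_z$. We have therefore removed all ramification over $F_2$ in residue characteristic other than $l$.

\smallskip\emph{Removing ramification at $l$.} Let $\cV$ be a regular projective model over $\cO_k$ with function field $F_1$. Let $\cO$ be the strict henselization of $\cO_k$ at $\lambda$, with fraction field $k'$, and let $\Phi$ be the maximal pro-$l$ quotient of $\pi_1(\cV_\cO)$. The group $H^2(\Phi,\F_l)$ injects into $H^2(\cV_\cO,\F_l)$. The latter vanishes by proper base change, because the special fibre is a proper curve over $\overline{\F}_l$ \cite[X, 5.2]{SGA4}. Thus $\Phi$ is free.

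Let $U_1\to U$ be the covering given by $F_1$, and $\Delta_1\subset\Delta$ the corresponding subgroup of index $l$. Using a point above $\infty$, write
$$\pi_1(U_{1,k'})=\pi_1(U_{1,\bar k})\rtimes G_{k'}.$$
This group surjects onto $\Phi$, and $G_{k'}$ maps trivially because the point extends to an $\cO$-point. We obtain a surjection $\spe:\Delta_1\to\Phi$. It has a section $s$, so its kernel is normally generated by the elements $\gamma^{-1}s(\spe\gamma)$, as $\gamma$ runs through $O(n)$ generators of $\Delta_1$. We impose these as our last relations, and call the resulting group $\tP$.

The map $\pi_1(U_{1,k'})\to\tP$ kills both $G_{k'}$ and $\ker\spe$, and so factors through $\Phi$. The extension of $F_1$ cut out by $\tP$ is therefore \'etale over the fibre of $\cV$ at $\lambda$. In particular it is unramified at all valuations of residue characteristic $l$.

We must check that these last relations lie in $G_2$. By purity, it suffices to show that $F_2/F_1$ is unramified at each discrete valuation $w$ given by a codimension one point of $\cV$ of characteristic $0$ or $l$. Note that any $n-1$ of the $f_j^{1/l}$ generate $F_2$ over $F_1$. In characteristic $0$, all but at most one of the $f_j$ are units at $w$, and we are done. In characteristic $l$, at most one $i$ has $w(t-i)\ge w(n)$, since $n$ is a power of $l$ and $1,\dots,n$ are distinct modulo $n$. For every other $j$,
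$$w(f_j-1)>2w(l)\ge w(\lambda^l).$$
Then $\lambda^{-l}((1+\lambda z)^l-f_j)$ is a monic integral polynomial in $z$, whose reduction is $z^l+uz$ with $u\neq0$. So $f_j^{1/l}$ generates an unramified extension, as required.

\smallskip
Let $P$ be the image of $G_2$ in $\tP$. Part (1) is now clear, and part (2) follows from purity on $\cX_n$. For (3), only the real places remain to be considered, so let $l=2$. The real points of $X_n$ lie above the closed interval $\PP^1(\R)-(1-4n,n)$, and $X_n(\R)$ is a trivial covering of its interior. Hence every component of $X_n(\R)$ contains a point above $\infty$. In each finite quotient of $P$, the class of complex conjugation is locally constant on $X_n(\R)$ and trivial above $\infty$. It is therefore trivial at every real point.
\end{proof}

We use the Golod--Shafarevich inequality in the following form; see \cite[Ch.~7]{Koch} or \cite{Er}. Let $\cF$ be a free pro-$l$ group of finite rank $d$. Its Zassenhaus subgroups $\cF_j$ are open and normal, and $\cF_2$ is the Frattini subgroup. Suppose that we are given finitely many elements $\rho_a\in\cF_{j_a}$, with $j_a\ge2$, and that
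$$1-d\tau+\sum_a\tau^{j_a}<0\quad\text{for some }\tau\in(0,1).$$
Then the quotient of $\cF$ by the relations $\rho_a$ is infinite.

\begin{corollary}\label{cor-flex}
Suppose that $n$ is sufficiently large. Let $H_1,H_2,\dots$ be closed subgroups of $P$, each generated by at most $n/2$ elements. For every $m$, there is an infinite quotient of $P$ in which $H_a$ has trivial image for at least $m$ values of $a$. In particular $P$ is infinite.
\end{corollary}

\begin{proof}
Put $r=\lfloor n/2\rfloor$ and choose a generating tuple $g_a\in P^r$ for each $H_a$. After passing to a subsequence, the $g_a$ converge to some $g\in P^r$. Let $Q$ be the quotient of $\tP$ by the normal closure of the entries of $g$. By Proposition \ref{prop-tower}(1), $Q$ has generator rank $d\ge n/2$ and relation rank $R=O(n^2/\log n)$. For $n$ large in terms of $l$ alone, we thus have $d>2$ and $R<d^2/4$.

Take a minimal presentation $\cF\to Q$, and put $\tau=2/d$. Then $1-d\tau+R\tau^2<0$, so there is a $j\geq2$ with
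$$1-d\tau+R\tau^2+mr\tau^j<0.$$
The image of $\cF_j$ in $Q$ is open, and the images of the $g_a$ tend to the identity. So we can find $m$ values of $a$ for which all entries of $g_a$ lift to $\cF_j$. Adding these $mr$ lifts as relations leaves an infinite quotient of $\tP$, in which the image of $P$ has finite index.
\end{proof}

\section{Review of certain facts from Arakelov theory}\label{sec-review}

Let $\cY$ be a regular integral surface, projective and flat over $\Z$. We write $\cY(\C)$ for the set of all its complex points, which need not be connected. An \emph{arithmetic divisor} is a pair $(D,g)$, where $g=-\log\|1_D\|$ for a smooth conjugation-invariant metric on $\cO(D)$; we identify it with that hermitian line bundle. Its curvature is $dd^cg+\delta_D$, where $dd^c\log|z|=\delta_0$. For a hermitian line bundle $\Lb$ and a horizontal prime divisor $Z$, let $\adeg(\Lb|Z)$ be the Arakelov degree of $\Lb$ on $Z$, or equivalently on its normalization. The intersection pairing is symmetric and bilinear, and satisfies
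\begin{equation}\label{eq-pairing}
\Lb\cdot(Z,g)=\adeg(\Lb|Z)+\int_{\cY(\C)}g\,c_1(\Lb),\qquad \Lb\cdot(0,\varphi)=\int_{\cY(\C)}\varphi\,c_1(\Lb).
\end{equation}
In particular $(0,\varphi)^2=-\frac1{2\pi}\|\nabla\varphi\|_2^2$. We allow real linear combinations.

\begin{theorem}[Faltings \cite{Fa}, Hriljac \cite{Hr}; see also {\cite[\S5]{Bost}}]
An arithmetic divisor $D$ of degree zero on the generic fibre of $\cY$ has $D^2\le0$.
\end{theorem}

So the pairing is not positive definite on any plane. It follows that if $H^2>0$, then $D^2\le(D\cdot H)^2/H^2$ for every $D$.

\begin{corollary}\label{cor-star}
Suppose that $H,D_0,D_1,\dots,D_s$ are arithmetic divisors with $H^2>0$. Suppose that for distinct $i,j\ge1$ we have $D_i\cdot D_j\ge0$, and that for $i\ge1$ we have $D_0\cdot D_i\ge a_i\ge0$, $D_i^2\ge-q_i$ and $|D_i\cdot H|\le q_i$, where $q_i>0$. Then
$$D_0^2+\sum_i\frac{a_i^2}{q_i}\le\frac{(|D_0\cdot H|+\sum_ia_i)^2}{H^2}.$$
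\end{corollary}

\begin{proof}
Take $D=D_0+\sum_i(a_i/q_i)D_i$.
\end{proof}

Now let $\cX$ and $x_0$ be as in Theorem \ref{main2}. Fix a hermitian line bundle $\Hb$ on $\cX$ with $\Hb^2>0$, for instance an ample one with a suitably scaled metric. Call a connected finite \'etale covering $\pi:\cY\to\cX$ \emph{admissible} if $x_0$ splits completely in it. If its degree is $N$, then $(\pi^*\Hb)^2=N\Hb^2$, and the preimage of the section $x_0$ consists of $N$ disjoint sections $Y_1,\dots,Y_N$.

We choose Green functions on all such coverings at once. Give $\cX(\C)$ and $\cY(\C)$ their hyperbolic metrics, and fix $\delta>0$ less than the length of every closed geodesic on $\cX(\C)$. Fix $\varepsilon>0$ so that $\{|z|\le\varepsilon\}$ has hyperbolic radius less than $\delta/4$ in the unit disc. For $Q\in\cY(\C)$, uniformize the component containing $Q$ by the unit disc so that $0\mapsto Q$, and let $B(Q)$ be the image of $\{|z|\le\varepsilon\}$. This is an embedded disc, mapping isomorphically to $B(\pi Q)$. The discs around distinct points of a fibre of $\pi$ are more than $\delta/2$ apart.

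Fix a smooth probability density $\nu$ supported in $[\varepsilon/2,\varepsilon]$, and define
$$G_Q=\int\log^+(s/|z|)\,\nu(s)\,ds\ \text{ on }B(Q),\qquad G_Q=0\ \text{ elsewhere}.$$
Then $G_Q\ge0$, and $G_Q=\kappa-\log|z|$ near $Q$, where $\kappa=\int\log s\,\nu(s)\,ds$. The form $\mu_Q=dd^cG_Q+\delta_Q$ is an average of uniform measures on circles. It is smooth and non-negative, has mass $1$, and is supported in $B(Q)$. For a closed point $y$ of the generic fibre, with closure $Z_y$, put
$$d_y=[k(y):\Q],\qquad \hZ_y=\Bigl(Z_y,\sum_{Q\in Z_y(\C)}G_Q\Bigr).$$
We write $\hY_i$ for the arithmetic divisor obtained in this way from $Y_i$.

For a closed point $x\ne x_0$ of $X$, define $h(x)$ and $\Lambda(x)$ by
$$d_xh(x)=\adeg(\hZ_{x_0}|Z_x)=\sum_v\lambda_v,\qquad \Lambda(x)=\sum_v\lambda_v^2.$$
Here $v$ runs over the finite places of $k(x)$ and its $d_x$ embeddings in $\C$, all of which we call places. For finite $v$, $\lambda_v$ is $\log\mathrm{N}v$ times the multiplicity at $v$ of the pullback of $Z_{x_0}$. For an embedding, it is the value of the Green function of $\hZ_{x_0}$ at the corresponding point. Every $\lambda_v$ is non-negative, and with $h(x_0)=0$ the function $h$ is a height. Any two heights satisfy $h'+1\ll h+1$, so it is enough to prove Theorem \ref{main2} for this one.

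\begin{proposition}\label{prop-est}
There is a constant $c\ge1$ such that the following hold for every admissible covering, every closed point $x\ne x_0$ of $X$, and every point $y$ above $x$.
\begin{enumerate}
\item Any two distinct closed points $y',y''$ of the generic fibre of $\cY$ satisfy $\hZ_{y'}\cdot\hZ_{y''}\ge\adeg(\hZ_{y'}|Z_{y''})\ge0$.
\item $\hZ_y^2\ge d_y\bigl(\log\rd k(y)-c(h(x)+1)\bigr)$ and $|\hZ_y\cdot\pi^*\Hb|\le c\,d_y(h(x)+1)$.
\item $\hY_i^2\ge-c$ and $|\hY_i\cdot\pi^*\Hb|\le c$.
\item Put $\alpha(i,y)=\adeg(\hY_i|Z_y)$. For each $i$,
$$\sum_{y\mid x}\alpha(i,y)=d_xh(x),\qquad\sum_{y\mid x}\alpha(i,y)^2\ge\Lambda(x).$$
If $k(y)=k(x)$, the same holds with $y$ fixed and the sums taken over $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from (\ref{eq-pairing}), since all $G_Q$ and $\mu_Q$ are non-negative.

For (2), give the dualizing sheaf $\omega_{\cY/\Z}$ the metric for which $\|dz\|=e^\kappa$ at $Q$, where $z$ is the coordinate on $B(Q)$. This is a constant multiple of the hyperbolic metric. As $\pi$ is \'etale, the resulting hermitian line bundle is the pullback of the corresponding bundle $\overline\omega$ on $\cX$. Write $Z_y=\Spec R$, with $R$ an order in $k(y)$. The adjunction formula \cite[\S\S6.4, 9.1]{Liu} gives
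$$(\omega_{\cY/\Z}\otimes\cO(Z_y))|_{Z_y}\cong\mathrm{Hom}(R,\Z).$$
The trace generates a submodule of index $|\mathrm{disc}\,R|$. At $Q\in Z_y(\C)$ it corresponds to $\pm dz/z$, whose norm is $\exp(-\sum_{Q'\ne Q}G_{Q'}(Q))\le1$, the sum being over the other points of $Z_y(\C)$. Hence
$$\hZ_y^2\ge\adeg(\hZ_y|Z_y)\ge\log|\mathrm{disc}\,R|-\adeg(\pi^*\overline\omega|Z_y)\ge d_y\bigl(\log\rd k(y)-h_{\overline\omega}(x)\bigr),$$
where $h_{\Lb}(x)=\adeg(\Lb|Z_x)/d_x$. By (\ref{eq-pairing}) we also have $\hZ_y\cdot\pi^*\Hb=d_y(h_{\Hb}(x)+O(1))$, with a constant independent of $\pi$. Since $h$ comes from an ample divisor, $|h_{\overline\omega}|$ and $|h_{\Hb}|$ are $O(h+1)$. This proves (2), and the same calculation above $x_0$ proves (3).

For (4), note that $\cY\times_\cX\Spec\cO_{k(x)}=\coprod_{y\mid x}\Spec\cO_{k(y)}$. Suppose that $v$ is a finite place with $\lambda_v>0$. It maps to a point of $Z_{x_0}$, over which $\pi$ is split. So there are exactly $N$ places $w_1,\dots,w_N$ above $v$ in this disjoint union, each of norm $\mathrm{N}v$, and we may number them so that $w_i$ maps into $Y_i$. Since $\pi^*Z_{x_0}=\sum Y_i$ and the $Y_i$ are disjoint, $w_i$ contributes $\lambda_v$ to the degree of $\hY_i$, and nothing to that of any other $\hY_j$. The same is true for an embedding $v$ with $\lambda_v>0$, because the corresponding point has one preimage in each of the $N$ discs above the disc around $x_0$ which contains it.

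So $\alpha(i,y)$ is the sum of those $\lambda_v$ for which $w_i$ is a place of $k(y)$. For fixed $i$, each $v$ occurs for exactly one $y$. If $k(y)=k(x)$, then for this $y$ each $v$ occurs for exactly one $i$. In either case the $\lambda_v$ are partitioned into groups, which preserves their sum and can only increase the sum of squares.
\end{proof}

\begin{lemma}\label{lem-squares}
For every $T>0$ we have $\Lambda(x)/d_x\ge T\bigl(h(x)-T(e^T+1)\bigr)$. Consequently there is an absolute constant $c_0>0$ with
$$1+\Lambda(x)/d_x\ge c_0\,(h(x)+1)\log(2+h(x)).$$
\end{lemma}

\begin{proof}
A finite place with $0<\lambda_v<T$ lies above a prime less than $e^T$. So at most $d_x(e^T+1)$ places have $0<\lambda_v<T$, and all others satisfy $\lambda_v^2\ge T\lambda_v$. This gives the first claim. The second is trivial for bounded $h(x)$, and for large $h(x)$ we take $T=\frac12\log h(x)$.
\end{proof}

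\section{Proofs of the main theorems}\label{sec-proof}

We treat the two theorems together. Steps A to D prove Theorem \ref{main2}, and Step E deduces Theorem \ref{main1}.

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
\emph{Step A:} Let $P$ be an infinite quotient of $\pi_1(\cX)$ in which $x_0$ splits completely. Let $\Sigma$ be any finite set of closed points $x\ne x_0$ with $P_x$ finite, and put
$$q_x=c\cdot\#P_x\cdot d_x(h(x)+1).$$
The open normal subgroups of $P$ give admissible coverings $\pi:\cY\to\cX$ of arbitrarily large degree $N$. In any of them, a point $y$ above $x\in\Sigma$ has $d_y\le\#P_x\cdot d_x$. By Proposition \ref{prop-est}:
\begin{itemize}
\item The divisors $\hZ_y$, for $y$ above $\Sigma$, have non-negative mutual intersections.\hfill(A1)
\item For $y$ above $x\in\Sigma$ we have $\hZ_y^2\ge-q_x$ and $|\hZ_y\cdot\pi^*\Hb|\le q_x$.\hfill(A2)
\end{itemize}
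We may therefore use the $\hZ_y$ as $D_1,\dots,D_s$ in Corollary \ref{cor-star}, with $H=\pi^*\Hb$. We do so for two choices of $D_0$.

\smallskip\emph{Step B:} Take $D_0=\hY_1$ and $a_y=\alpha(1,y)$. Parts (1), (3) and (4) of Proposition \ref{prop-est} give
$$-c+\sum_{x\in\Sigma}\frac{\Lambda(x)}{q_x}\le\frac{\bigl(c+\sum_{x\in\Sigma}d_xh(x)\bigr)^2}{N\Hb^2}.$$
Nothing here depends on the covering except $N$. Letting $N\to\infty$, we find
\begin{equation}\tag{B}
\sum_{x\in\Sigma}\frac{\Lambda(x)}{q_x}\le c.
\end{equation}

\smallskip\emph{Step C:} Inequality (B) says little about points of very small height, and for these we use a divisor supported at infinity. Fix a smooth partition of unity $\varphi_1,\dots,\varphi_J$ on $\cX(\C)$, with each $\varphi_j$ supported in a disc of diameter less than $\delta/2$. Lift each $\varphi_j$ to one of the discs above it in $\cY(\C)$, and extend by zero. Add these lifts, and average the sum with its complex conjugate to get a conjugation-invariant function $\varphi\ge0$. Then:
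\begin{itemize}
\item The values of $\varphi$ on any fibre of $\pi$ add up to $1$.\hfill(C1)
\item $\varphi$ is supported in $2J$ discs of diameter less than $\delta/2$.\hfill(C2)
\item $(0,\varphi)^2\ge-E$, where $E=\frac1{2\pi}\bigl(\sum_j\|\nabla\varphi_j\|_2\bigr)^2$.\hfill(C3)
\end{itemize}
Put $b(Q)=\int\varphi\,\mu_Q\ge0$. As $Q$ runs through the fibre above a point $Q_0$, the forms $\mu_Q$ add up to $\pi^*\mu_{Q_0}$, so the $b(Q)$ add up to $1$ by (C1). The discs $B(Q)$ are more than $\delta/2$ apart, so by (C2) at most $2J$ of the $b(Q)$ are non-zero. Their squares therefore add up to at least $1/(2J)$.

Take $D_0=(0,\varphi)$ and $a_y=D_0\cdot\hZ_y=\sum_{Q\in Z_y(\C)}b(Q)$. Summing over the $d_x$ complex points of $Z_x$, we get
$$\sum_{y\mid x}a_y=d_x,\qquad\sum_{y\mid x}a_y^2\ge\frac{d_x}{2J}.$$
Also $D_0\cdot\pi^*\Hb=\int c_1(\Hb)$, by (C1). So the right hand side in Corollary \ref{cor-star} again tends to zero as $N\to\infty$, and (C3) gives
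\begin{equation}\tag{C}
\sum_{x\in\Sigma}\frac{d_x}{q_x}\le2JE.
\end{equation}
Adding (B) and (C), and applying Lemma \ref{lem-squares}, we obtain
$$\sum_{x\in\Sigma}\frac{\log(2+h(x))}{\#P_x}\le\frac{c\,(c+2JE)}{c_0}.$$
The bound depends on neither $\Sigma$ nor $P$. Allowing for the term $x=x_0$, this proves Theorem \ref{main2}(1).

\smallskip\emph{Step D:} Now suppose that $x\ne x_0$ and that $P_x$ has infinite index in $P$. Being closed, $P_x$ lies in open subgroups of arbitrarily large index $N$. These give admissible coverings having a point $y$ above $x$ with $k(y)=k(x)$. We exchange the roles of $x$ and $x_0$, applying Corollary \ref{cor-star} with $D_0=\hZ_y$, $D_i=\hY_i$, $a_i=\alpha(i,y)$ and $q_i=c$. By Proposition \ref{prop-est},
$$d_x\bigl(\log\rd k(x)-c(h(x)+1)\bigr)+\frac{\Lambda(x)}c\le\frac{\bigl((c+1)d_x(h(x)+1)\bigr)^2}{N\Hb^2}.$$
Let $N\to\infty$, and use Lemma \ref{lem-squares} with $T=c(c+1)$. The result is
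$$h(x)+\log\rd k(x)\le c+(c+1)T(e^T+1).$$
After enlarging the constant to allow for $x=x_0$, this proves Theorem \ref{main2}(2).

\smallskip\emph{Step E:} Finally take $\cX=\cX_n$, with $x_0$ and $P$ as in section \ref{sec-tower} and $n$ large enough for Corollary \ref{cor-flex}. Let $C$ be the constant of Theorem \ref{main2}, and choose an integer $m>C/\log2$.

Suppose that there were infinitely many distinct closed points $x_1,x_2,\dots$ with $\rk_l\Cl(k(x_a))\le n/2$. By Proposition \ref{prop-tower}(3), each $P_{x_a}$ is generated by at most $n/2$ elements. Corollary \ref{cor-flex} then provides an infinite quotient of $P$ in which $m$ of these points split completely. So does $x_0$, by Proposition \ref{prop-tower}(2). Theorem \ref{main2}(1), applied to this quotient, gives $m\log2\le C$. This contradiction proves Theorem \ref{main1}(1).

If $h(x)+\log\rd k(x)>C$, then $P_x$ has finite index in the infinite group $P$. By Proposition \ref{prop-tower}(3), the $l$-class field tower of $k(x)$ is infinite. This proves Theorem \ref{main1}(2).
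\end{proof}

\appendix
\section{Some simple deductions}\label{app}

\begin{proof}[Proof of Corollary \ref{cor1}]
We may suppose that some $P_{x_1}$ is finite. Let $k'/k(x_1)$ be the finite extension which it cuts out. Choose a regular projective model $\cX'$ of $X_{k'}$ mapping to $\cX$. The image $P'$ of $\pi_1(\cX')$ has finite index in $P$, so is infinite, and $x_1$ gives a $k'$-point which splits completely in it. Every closed point $x$ of $X$ lies below a closed point $x'$ of $X_{k'}$, and $\#P'_{x'}\le\#P_x$. Now apply Theorem \ref{main2}(1) to $\cX'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We know that $x_0\in X_n(L)$. By Theorem \ref{main1}(1), it suffices to bound $\rk_l\Cl(K)$ for the number fields $k\subset K\subset L$.

In case (1), $\lambda$ is the only prime of $k$ above $l$, and $k$ has no cyclic extension of degree $l$ unramified at all finite primes. So an inertia group at $\lambda$ surjects onto the Frattini quotient of $\Gal(L/k)$, and $\lambda$ is totally ramified in $L$. The Hilbert $l$-class field of $K$ lies in $L$, and is unramified over $K$. It therefore equals $K$.

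In case (2), let $K_0\subset K_1\subset\cdots$ be the layers of $L$. Since $\mu=0$, the ranks $\rk_l\Cl(K_j)$ are bounded by some $r$ \cite[Proposition 13.23]{Wa}. We have $KK_0=K_j$ for some $j$. By class field theory, the cokernel of the norm $\Cl(K_j)\to\Cl(K)$ has order at most $[K_j:K]\le[K_0:k]$. Hence $\rk_l\Cl(K)\le r+\log_l[K_0:k]$.
\end{proof}

\end{document}
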